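\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\title[Fano hypersurfaces in homogeneous spaces]{On Fano hypersurfaces in rational homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
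\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $Y$ be a rational homogeneous space with $-K_Y=rL$. We prove that every nonsingular Fano hypersurface $X\in|dL|$ with $d\geq\sqrt{r}$ has a K\"ahler-Einstein metric. There is no restriction on the type or the Picard rank of $Y$, and $X$ is not assumed to be general. The precise numerical condition is weaker than $d\geq\sqrt r$; for projective spaces and quadrics it holds in every degree $d\geq 2$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
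\tableofcontents

\section{Introduction}\label{intro_section}

We work over $\C$. Many of the known Fano manifolds of Picard rank one are cut out in rational homogeneous spaces. The ambient space is always K\"ahler-Einstein, and one would like to know when this property is passed on to all nonsingular members of a family. For the threefolds of degree $22$, which lie in $\Gr(3,7)$, the members with a $\C^*$-action were settled by Cheltsov and Shramov \cite{CS} and by Fujita \cite{V22}; see \cite{KLPZ} for later developments. The proofs in \cite{CS,V22} rest on a list of invariant curves, and no such list is available in high dimension or without a group action.

The first case to understand in arbitrary dimension is that of hypersurfaces. For hyperplane sections the answer can be negative: a nonsingular hyperplane section of $\Gr(2,5)$ is not K-semistable \cite{unstable} (see also \cite{AD,BM}). For hypersurfaces of degree at least three in projective space, K-stability is a well-known conjecture \cite[Problem 6]{XZ}. Fujita \cite{alpha} proved it in index one, and Abban and Zhuang \cite{AZ1,AZ2} proved it in index two and when the dimension is at least the cube of the index. The following was obtained recently by K.\ Liu and H.\ Xu, to whom we also refer for the other proofs in the cubic case.

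\begin{thm}[{\cite[Theorem 1.1]{LX}}]
A nonsingular Fano hypersurface of degree $d\geq 3$ and dimension $m$ in $\pr^{m+1}$ is K-stable if $d\leq 4$, if $m\leq 2d$, or if $(d,m)=(5,11)$.
\end{thm}

In a quadric, general Fano hypersurfaces of degree at least two are K-stable \cite{CDD}, and so are all nonsingular ones of degree two \cite{AGP}. Much less is known in other homogeneous spaces. Our result treats all of them at once.

\begin{thm}\label{main_thm}
Let $Y$ be a rational homogeneous space of dimension $n$, and let $L$ be an ample line bundle with $-K_Y=rL$, $r\in\Z$. Let $X\in|dL|$ be nonsingular, where $2\leq d<r$. Assume that
\begin{equation}\label{main_ineq}
(r-2d)(n+1-r)<d(d-1)(n+1).
\end{equation}
Then $X$ is K-stable, unless $(Y,L,d)=(\pr^n,\sO(1),2)$. In all cases $X$ has a K\"ahler-Einstein metric.
\end{thm}

\begin{corollary}
A nonsingular Fano hypersurface $X\in|dL|$ with $d\geq 2$ has a K\"ahler-Einstein metric in each of the following cases.
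\begin{enumerate}
\item $Y$ is arbitrary and $d(d+1)\geq r$. For example, $Y=\Gr(k,N)$ with the Pl\"ucker polarization and $d\geq\sqrt N$, for any $k$.
\item $Y$ is a projective space or a quadric, with $L=\sO(1)$.
\end{enumerate}
\end{corollary}

Indeed, $r-2d\leq d(d-1)$ in the first case, and $n+1-r\leq 1$ in the second. In particular, all degrees $d\geq 2$ are covered when $r\leq 6$, and all degrees $d\geq 3$ when $r\leq 12$. By \cite{TY}, the complement $Y\setminus X$ in Theorem \ref{main_thm} carries a complete Ricci-flat K\"ahler metric. We expect that \eqref{main_ineq}, which excludes fewer than $\sqrt r$ degrees, is unnecessary, but we have not been able to remove it. We prove nothing here about higher codimension.

The proof does not analyze centers of valuations. We take an optimal degeneration of $X$, given by \cite{LXZ}, and extend it to a degeneration of $Y$ whose central fiber is not a cone over the limit of $X$ (\S\ref{val_section}). Along this degeneration we estimate one regularized integral from both sides (\S\ref{reg_section}). The lower bound comes from the Hodge norm of the extension class of $X\subset Y$; the relation between that class and cones goes back to Wahl \cite{wahl}. The upper bound has two ingredients. The first is that the equation of $X$ is controlled by forms of degree $d-1$ (\S\ref{bergman_section}). This is proved by the convexity method of Berndtsson and Lempert \cite{BL}, and resembles Chudnovsky's inequality (cf.\ \cite{HS}). The second is a bound for oscillatory integrals that is uniform under perturbations of degree $d-1$ (\S\ref{osc_section}). It is a form of the semicontinuity of the minimal exponent \cite{steenbrink}, which we prove on the cone over $Y$ by the restriction argument of Musta\c{t}\u{a} and Popa \cite{MP}. Minimal exponents were related to GIT stability by Park \cite{park}.

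\section{Graded valuations}\label{val_section}

We fix $Y$, $L$, $X$, $n$, $r$, $d$ as in Theorem \ref{main_thm}, but we do not assume \eqref{main_ineq} until \S\ref{proof_section}. Note that $3\leq r\leq n+1$. Put $\alpha:=r/d>1$. Let $G$ be the simply connected cover of the semisimple group $\Aut^0(Y)$. The ring $R=\bigoplus_k R_k:=\bigoplus_kH^0(Y,kL)$ is generated in degree one with quadratic relations \cite{ramanathan}. The cone $\hat Y:=\Spec R\subset\A^N$ has rational singularities, and $\hat Y\setminus\{0\}$ carries a nowhere vanishing $G$-invariant $(n+1)$-form $\Omega$ of degree $r$. Let $f\in R_d$ define $X$. Then $\bar R:=R/(f)$ is the section ring of $(X,L)$, and the residue $\Omega/df$ has degree $r-d$.

\begin{definition}
Let $Z$ be a klt Fano variety, let $H$ be a Weil divisor with $-K_Z\sim\rho H$, and let $B:=\bigoplus_kH^0(Z,kH)$. A \emph{graded valuation} of $B$ is a $\Z$-valued valuation of the form
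\[
w\Big(\sum_k b_k\Big)=\min_k\big(w_0(b_k)+\sigma k\big),
\]
where $\sigma\in\Q$ and $w_0$ is a rational multiple of a divisorial valuation over $Z$, or is trivial. We put
\[
A(w):=A_Z(w_0)+\rho\sigma,\quad S(w):=S(H;w_0)+\sigma,\quad \beta(w):=A(w)-\rho S(w).
\]
Here $A_Z$ is the log discrepancy and $S(H;w_0)$ is the expected vanishing order. Thus $S(w)$ is the limit of the average of $w/k$ over a basis of $B_k$ compatible with $w$. We say that $w$ is \emph{normal} if $\gr_wB$ is a finitely generated normal domain.
\end{definition}

We recall the standard dictionary (see \cite{BHJ1,vst,LWX}). Let $\Omega_Z$ be the homogeneous generator of the canonical module of $B$. If $w=\ord_E$ for a prime divisor $E$ on a birational model of $\Spec B$, then $A(w)=1+\ord_E\Omega_Z$. If $w$ is normal, then the Rees algebra
\[
\bigoplus_{j\in\Z}\{b\in B\mid w(b)\geq j\}\,\tau^{-j}
\]
defines a test configuration over $\A^1_\tau$ with normal central fiber, and it is the section ring of a $\Q$-Cartier Weil divisor on the total space. The relative form $\tau^{-A(w)}\Omega_Z$ is regular and nowhere zero on the locus where the spectrum of the Rees algebra is smooth over $\A^1$. The Donaldson-Futaki invariant is a positive multiple of $\beta(w)$.

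Since $Y$ is K\"ahler-Einstein, it is K-polystable \cite{berman}. Hence a normal valuation $W$ of $R$ satisfies
\begin{equation}\label{Y_ineq}
\beta(W)\geq 0.
\end{equation}
If equality holds, then after $W$ is replaced with a multiple, $W-S(W)\deg$ is the lowest weight with respect to a one-parameter subgroup of $G$.

\begin{lemma}\label{optimal_lemma}
If $X$ is not K-stable, then $\bar R$ has a normal valuation $v$, not proportional to $\deg$, such that $\beta(v)\leq 0$ and $\gr_v\bar R$ has no nonzero derivation of degree $\leq -d$.
\end{lemma}

\begin{proof}
The stability threshold $\delta$ of $X$ is at most $1$. By \cite[Theorems 1.2 and 1.8]{LXZ}, it is computed by a prime divisor $F$ over $X$, and $(X,(1-\delta)D)$ is K-semistable when $mD$ is a general member of $|-mK_X|$ for sufficiently divisible $m$. We choose $D$ not containing the center of $F$, so that $F$ computes the threshold $1$ of this pair. By \cite[Theorem 4.1]{BX} and \cite[Lemma 3.1]{LWX}, $F$ induces a special test configuration $\sX$ whose central fiber $(X_0,(1-\delta)D_0)$ is K-semistable.

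Put $v:=\ord_F$ and $\bar B:=\gr_v\bar R$. Then $\beta(v)\leq 0$. Let $\sL$ be the Weil divisor on $\sX$ given by the Rees algebra. For $k\geq 0$, the sheaf $\sO(k\sL)$ is Cohen-Macaulay \cite[Corollary 5.25]{KoMo} and has no $H^1$ by the Kawamata-Viehweg vanishing theorem. Hence $\bar B=\bigoplus_kH^0(X_0,k\sL|_{X_0})$, and $v$ is normal.

Let $\xi\neq 0$ be a derivation of $\bar B$ of degree $-e\leq -d$. It is locally nilpotent, so the fraction field of $\bar B$ is $K(T)$, where $K$ is the fraction field of $\ker\xi$ and $\xi=\partial/\partial T$. The order at $T=\infty$ is the graded valuation
\[
u(b)=-\max\{j\mid \xi^jb\neq 0\}.
\]
The divergence of $\xi$ has negative degree, so it is zero. Thus $\Omega_{X_0}$ is the product of $dT$ and a top form of $K$, and $A(u)=-1$. The rank of $\xi^j$ on $\bar B_k$ is at most $\dim\bar B_{k-je}$. Summing over $j$ and using $\dim\bar B=n$, we get $S(u)\geq-1/(en)$.

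The equation of $mD_0$ lies in the weight zero part $\bar R/\{v>0\}$ of $\bar B$. This ring is generated in degree one, so it is killed by $\xi$. Hence $u$ takes the value $0$ on that equation, and K-semistability gives
\[
-1=A(u)\geq\delta(r-d)S(u)\geq-\frac{r-d}{en}.
\]
This contradicts $r\leq n+1$.
\end{proof}

The constant
\[
c_0:=\frac{d(n+1)-r}{dn}\in(0,1)
\]
is the upper bound, found by Li and Sun \cite{LS}, for those $c$ with $(Y,cX)$ K-semistable.

\begin{proposition}\label{ext_proposition}
Let $v$ be as in Lemma \ref{optimal_lemma}. After replacing $v$ with a multiple, there is a normal valuation $W$ of $R$ inducing $v$ on $\bar R$, with the following properties.
\begin{enumerate}
\item\label{ext1} $(\gr_WR)/(\ini f)=\gr_v\bar R$.
\item\label{ext2} $\beta(W)=\beta(v)+c_0\big(W(f)-dS(W)\big)$.
\item\label{ext3} $\gr_WR$ has no nonzero derivation of degree $-d$.
\end{enumerate}
\end{proposition}

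\begin{proof}
Fix homogeneous $\bar y_1,\dots,\bar y_p\in\bar R$ whose initial forms generate $\bar B=\gr_v\bar R$. Write $\bar B=\C[U_1,\dots,U_p]/(\Phi_1,\dots,\Phi_q)$, where $U_i$ has weight $v(\bar y_i)$ and each $\Phi_j$ is homogeneous for both degree and weight. Homogeneous lifts $y_i\in R$ give a surjection $\C[U,T]\to R$ with $U_i\mapsto y_i$ and $T\mapsto f$. Give $T$ a weight $t\in\Q$. We call $t$ \emph{admissible} if, for some lifts, there are homogeneous relations $\Psi_j(U,T)$ whose parts of lowest weight satisfy $\ini\Psi_j\equiv\Phi_j$ modulo $T$. Each $\Phi_j$ is the initial form of a relation in $\bar R$, which lifts to a relation in $R$. So all large $t$ are admissible.

Let $t$ be admissible, and give $R$ the quotient filtration. The ring $B:=\C[U,T]/(\ini\Psi_j)$ surjects onto $\gr R$, and $B/(T)=\bar B$. Therefore
\[
\dim R_k\leq\dim B_k\leq\sum_{i\geq 0}\dim\bar B_{k-id}=\dim R_k.
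\]
Hence $B=\gr R$, and $T$ is not a zero divisor. As $B/(T)$ is a normal domain, so is $B$. After clearing denominators, the filtration is thus a normal valuation $W$ satisfying \eqref{ext1} and $W(f)=t$. Taking the residue along $\tau^{-t}f=0$, and counting weights, we get
\[
A(W)=A(v)+t,\qquad (n+1)S(W)=nS(v)+t/d.
\]
These give $t-dS(W)=\frac{n}{n+1}(t-dS(v))$ and \eqref{ext2}. By \eqref{Y_ineq}, the admissible $t$ are bounded below.

For fixed $y_i$ and $\Psi_j$, we can decrease $t$ until some $\ini\Psi_j$ involves $T$. At that moment the denominator of $t$ is at most $\max_j\deg\Phi_j$. So there is a smallest admissible $t$, and we take it.

Suppose that $\xi\neq 0$ is a derivation of $B$ of degree $-d$. We may assume that it is homogeneous for the weight. If $\xi T=0$, then dividing $\xi$ by the largest possible power of $T$ gives a nonzero derivation of $\bar B$ of degree $\leq -d$, which is impossible. So we may assume that $\xi T=1$. Since $\xi$ is locally nilpotent, $B=(\ker\xi)[T]$ and $\ker\xi\simeq\bar B$. By adding multiples of $f$ to the $y_i$, we can arrange that $\ini y_i\in\ker\xi$ without changing the filtration. Then each $\Phi_j$ is a relation in $B$, so we can choose $\Psi_j$ with $\ini\Psi_j=\Phi_j$. Now $t$ can be decreased, a contradiction.
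\end{proof}

The next lemma will handle the case of equality.

\begin{lemma}\label{git_lemma}
Let $\lambda$ be a nontrivial one-parameter subgroup of $G$ for which the lowest weight occurring in $f$ is $0$. Then $(Y,L,d)=(\pr^n,\sO(1),2)$.
\end{lemma}

\begin{proof}
The embedding by $|dL|$ contains no lines, so its dual variety is a hypersurface. Its equation is $G$-invariant. Hence the weight zero part of $f$ also defines a nonsingular divisor, and we may assume that $f$ is $\lambda$-invariant.

Write $Y\subset\pr(V)$, and let $-a<0<b$ be the extreme weights on $V$. The sets $Z_-:=Y\cap\pr(V_{-a})$ and $Z_+:=Y\cap\pr(V_b)$ are nonsingular and connected. At a point $y\in Z_-$, the form $f$ vanishes. Its differential is nonzero on the affine tangent space $T_y\subset V$, and pairs only with the weight $(d-1)a$. Thus $(d-1)a\leq b$, and similarly $(d-1)b\leq a$. So $d=2$ and $a=b$.

The spaces $E_y:=T_y\cap V_b$ form a subbundle $E$ of a trivial bundle on $Z_-$, and $df$ is a nowhere vanishing section of the ample bundle $E^\vee\otimes L$. Hence $\rank E>\dim Z_-$. In an affine chart of $\pr(V)$ at $y$, all weights lie in $[0,2a]$. An equivariant local parametrization of $Y$ is therefore linear on the part of weight $2a$, which shows that $\pr(E_y)\subset Z_+$. So $\dim Z_-\leq\dim\pr(E_y)\leq\dim Z_+$, and by symmetry $\pr(E_y)=Z_+$.

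In particular, the tangent space at the lowest weight vector contains the highest weight vector. The Borel subgroup fixing the former has a dense orbit through the latter. Thus $Y$ is contained in one of its projective tangent spaces, and $Y=\pr(V)$.
\end{proof}

\section{On the Bergman kernels}\label{bergman_section}

A function $h$ on $\hat Y\setminus\{0\}$ with $h(zx)=|z|^{-2r}h(x)$ determines, through $\Omega$, a measure on $Y$. We denote its integral by $\int_Yh$. A \emph{weight} is a function $\phi$ on $\hat Y\setminus\{0\}$ with $\phi(zx)=\phi(x)+\log|z|^2$, that is, a metric on $L$.

Fix a weight $\phi_0$ invariant under a maximal compact subgroup of $G$. It is K\"ahler-Einstein. Let $E$ be the Monge-Amp\`ere energy, normalized by $E(\phi_0)=0$ and $E(\phi+c)=E(\phi)+c$. Since $\phi_0$ minimizes the Ding functional (see \cite{bern2}), every continuous plurisubharmonic weight satisfies
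\begin{equation}\label{ding_ineq}
\int_Ye^{-r\phi}\leq C_0\,e^{-rE(\phi)},\qquad C_0:=\int_Ye^{-r\phi_0}.
\end{equation}

\begin{proposition}\label{bergman_proposition}
Let $\phi$ be a smooth weight of positive curvature, let $k\geq 1$, and let $y\in\hat Y\setminus\{0\}$. Then
\[
\max_{0\neq s\in R_k}\frac{|s(y)|^2}{\int_Y|s|^2e^{-(r+k)\phi}}\geq C_0^{-1}e^{k\phi(y)+rE(\phi)}.
\]
\end{proposition}

\begin{proof}
Adding a constant to $\phi$, we may assume that $E(\phi)=0$. There is a one-parameter subgroup $\lambda$ of $G$, with $\lambda(S^1)$ preserving $\phi_0$, that acts linearly with positive weights on an open cell $\C^n\subset Y$ centered at $[y]$. For $u\geq 0$ put $\chi_u:=\phi_0\circ\lambda(e^u)$. This is a geodesic ray, and $E(\chi_u)=0$ since the Futaki invariant of $Y$ vanishes. The measures $e^{-r\chi_u}$ are $S^1$-invariant of mass $C_0$, and they concentrate at $[y]$ as $u\to\infty$.

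For $T>0$, let $(\phi^T_u)_{0\leq u\leq T}$ be the weak geodesic from $\phi$ to $\chi_T$ \cite{chen}. The energy is affine along it, so $E(\phi_u^T)=0$. By the maximum principle, $|\phi^T_u-\chi_u|\leq M:=\sup|\phi-\phi_0|$. The continuous function
\[
h_T(u):=\log\max_{s}\frac{|s(y)|^2}{\int_Y|s|^2e^{-r\phi_u^T-k\phi}}
\]
is convex by \cite{bern1,BP}, because $kL=K_Y+(r+k)L$. The value $h:=h_T(0)$ does not depend on $T$.

The measure $e^{-r\chi_u}$ gives the unit ball of $\C^n$ a mass bounded below independently of $u$. The submean inequality along $S^1$-orbits therefore gives $h_T\leq M'$, with $M'$ independent of $u$ and $T$. By convexity,
\begin{equation}\label{convex_ineq}
h_T(u)\leq(1-u/T)h+(u/T)M'.
\end{equation}

Fix $s$ with $s(y)=1$. The measure $e^{-r\phi^T_u}$ has mass at most $C_0$ by \eqref{ding_ineq}, and it is dominated by $e^{rM}e^{-r\chi_u}$. Hence
\[
\int_Y|s|^2e^{-k\phi}e^{-r\phi_u^T}\leq C_0e^{-k\phi(y)}+o(1)\qquad(u\to\infty),
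\]
uniformly in $T\geq u$. Letting $T\to\infty$ and then $u\to\infty$ in \eqref{convex_ineq}, we obtain $h\geq k\phi(y)-\log C_0$.
\end{proof}

For a normal valuation $W$ of $R$, choose a basis $g_1,\dots,g_l$ of $R_{d-1}$ compatible with $W$, and put
\begin{equation}\label{g_def}
g_\tau:=\big(\tau^{-W(g_1)}g_1,\dots,\tau^{-W(g_l)}g_l\big)\colon\hat Y\to\C^l.
\end{equation}

\begin{corollary}\label{hull_corollary}
Let $t'<W(f)-\frac{d}{d-1}\beta(W)$. Then, for all small $\tau\neq 0$, we have $|f|\leq|\tau|^{t'}|g_\tau|^{d/(d-1)}$ on $\hat Y$.
\end{corollary}

\begin{proof}
Let $\sY$ be the test configuration of $W$. Take a sufficiently divisible $m$ and a compatible basis $(b_i)$ of $R_m$, and put
\[
\phi_\tau:=\frac1m\log\sum_i|\tau^{-W(b_i)}b_i|^2.
\]
By \cite{BHJ2}, $E(\phi_\tau)=(S(W)+o(1))\log|\tau|^{-2}$. The function $|\tau^{-W(f)}f|^2e^{-d\phi_\tau}$ extends continuously to $\sY$, so it is bounded for $|\tau|\leq 1$.

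The entries of $g_\tau$ are linearly independent on the central fiber. Integrating near one of its nonsingular points, we find $c>0$ with
\[
\int_Y|a\cdot g_\tau|^2e^{-(r+d-1)\phi_\tau}\geq c\,|\tau|^{2A(W)}|a|^2\qquad(a\in\C^l).
\]
Proposition \ref{bergman_proposition} with $k=d-1$ now gives $e^{(d-1)\phi_\tau}\leq|\tau|^{-2\beta(W)-o(1)}|g_\tau|^2$, uniformly on $\hat Y$. The assertion follows.
\end{proof}

\section{On oscillatory integrals}\label{osc_section}

Put $\ee(z):=\exp(z-\bar z)$, and fix a norm on $R_{d-1}$. This section is devoted to the following estimate.

\begin{proposition}\label{osc_proposition}
Let $\chi$ be a real smooth function on $\A^N$ with compact support, and let $\varepsilon>0$. There is a constant $C$ such that
\[
\Big|\int_{\hat Y}\chi\,\ee(\lambda f+g)\,|\Omega|^2\Big|\leq C|\lambda|^{-2\alpha+\varepsilon}
\]
for all $\lambda\in\C$ and $g\in R_{d-1}$ with $|\lambda|\geq\max\{1,\|g\|\}$.
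\end{proposition}

We first bound high moments. Let $q>0$ be even, and put $P:=\hat Y^q\subset\A^{Nq}$, $\rho:=qr$ and $p:=\lfloor q\alpha\rfloor-1$. Lift $f$ and a basis $g_1,\dots,g_l$ of $R_{d-1}$ to homogeneous polynomials, and set
\[
\Phi(x,z):=\sum_{j=1}^q(-1)^j\Big(f(x_j)+\sum_{i=1}^lz_ig_i(x_j)\Big),\qquad \Phi_0(x):=\Phi(x,0).
\]
With $\deg z_i=1$, both are homogeneous of degree $d$.

Let $M$ be the left $\sD$-module on $\A^{Nq}$ underlying the intersection Hodge module of $P$ \cite{saito1,saito2}. We index its Hodge filtration so that it starts with $F_0$. Since $P$ has rational singularities, the product of the forms $\Omega$ is a section $\omega\in F_0M$ (see \cite{KS}). It generates $M$, because $M$ is simple. We grade $M$ by the eigenvalues of $\Theta:=\sum\partial_{x}x$, where the sum runs over all coordinates of $\A^{Nq}$. Then $\deg\omega=\rho$.

Let
\[
\sM_0=M[\partial_s]\delta,\qquad\sM=M[z][\partial_s]\delta
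\]
be the direct images under the graph embeddings $s=\Phi_0$ and $s=\Phi$. Their Hodge filtrations are $F_j\sM_0=\bigoplus_iF_{j-i}M\,\partial_s^i\delta$ and $F_j\sM=\bigoplus_i(F_{j-i}M)[z]\,\partial_s^i\delta$. Let $V^\bullet$ be the $V$-filtration along $s=0$, indexed so that $\theta-\gamma$ is nilpotent on $\gr_V^\gamma$, where $\theta:=\partial_ss$. With $\deg\partial_s=-d$, all these filtrations are graded. The degree operator is $\Theta+d\theta$ on $\sM_0$, and $\Theta+\sum z_i\partial_{z_i}+d\theta$ on $\sM$.

\begin{lemma}\label{V_lemma}
We have $\omega\,\partial_s^p\delta\in V^1\sM$.
\end{lemma}

\begin{proof}
Let $P^\circ:=(\hat Y\setminus\{0\})^q$. Sections of $M$ are determined by their restrictions near $P^\circ$, where $\gr^F_jM=\omega_{P^\circ}\otimes\Sym^jN_{P^\circ}$. Since $P$ is cut out by quadrics, the normal bundle $N_{P^\circ}$ is a subbundle of a free module generated in degree $-2$. So a nonzero homogeneous section of $M$ that lies in $F_j$ along $P^\circ$ has degree at least $\rho-2j$. As $d\geq 2$, we obtain:
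\begin{itemize}
\item[$(*)$] A nonzero homogeneous section of $\sM_0$ that lies in $F_j$ along $P^\circ$ has degree at least $\rho-jd$. In particular, a section of $F_j\sM$ of degree $\rho-jd$ does not involve $z$.
\end{itemize}

Since $X$ is nonsingular, $f$ is a submersion on $\hat Y\setminus\{0\}$. Near any point other than the origin, $P$ is therefore a product with a nonsingular factor along which $\Phi_0$ is a submersion. Hence $\gr_V^\gamma\sM_0$ is supported at the origin for $\gamma<1$, and the eigenvalues of $\Theta$ on it are nonpositive. A homogeneous section with nonzero class there has degree at most $d\gamma<d$. Since $\rho-pd\geq d$, we get $\omega\partial_s^p\delta\in F_pV^1\sM_0$.

The Hodge filtration of the localization is
\[
F_p(\sM[s^{-1}])=\sum_{i=0}^p\partial_s^is^{-1}F_{p-i}V^1\sM,
\]
and likewise for $\sM_0$ (\cite[\S3.2]{saito1}, \cite[\S2.8]{saito2}). Moreover, $F_p(\sM_0[s^{-1}])$ is contained in the image of $F_p(\sM[s^{-1}])$ under $z\mapsto 0$. This is the argument for \cite[Theorem A]{MP}, applied to one variable $z_i$ at a time. Namely, let $\iota$ be the inclusion of $z_i=0$. The functor $\iota^!$ commutes with localization along $s$ by base change \cite[(4.4.3)]{saito2}. For any mixed Hodge module, $H^1\iota^!$ is the cokernel of $z_i$, and its Hodge filtration is the image of the intersection of $F_\bullet$ with a step of the $V$-filtration along $z_i$.

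Consequently,
\[
s^{-1}\omega\partial_s^p\delta=\sum_{i=0}^p\partial_s^is^{-1}u_i|_{z=0}
\]
for some $u_i\in F_{p-i}V^1\sM$ of degree $\rho-(p-i)d$. By $(*)$, the $u_i$ do not involve $z$. Put $u_0':=u_0-\omega\partial_s^p\delta$ and $u_i':=u_i$ for $i>0$, regarded as sections of $\sM_0$. Then $\sum_i\partial_s^is^{-1}u_i'=0$.

Suppose that some $u'_i$ is nonzero, and take the largest such $i$. Along $P^\circ$, the operator $s$ acts on $\gr^F\sM_0$ as multiplication by $\Phi_0$, which is injective. In particular $\sM_0$ has no $s$-torsion. Multiplying the relation by $s^{i+1}$ shows that $u_i'=su'$ with $u'\in\sM_0$. Then $u'$ lies in $F_{p-i}$ along $P^\circ$ and has degree $\rho-(p-i+1)d$, contrary to $(*)$. Hence $\omega\partial_s^p\delta=u_0\in V^1\sM$.
\end{proof}

\begin{lemma}\label{decay_lemma}
For every test function $\varphi(x,z)$, we have
\[
\int_{P\times\C^l}\varphi\,\ee(\lambda\Phi)\,|\omega|^2|dz|^2=O(|\lambda|^{-2p})\qquad(\lambda\to\infty).
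\]
\end{lemma}

\begin{proof}
Regard $|\Omega|^2$ as a distribution on $\A^N$. If a holomorphic differential operator $Q$ with polynomial coefficients kills $\Omega$, then $Q|\Omega|^2$ is supported at the origin and has antiholomorphic degree $r>0$, so it is zero. Taking external products, we obtain a sesquilinear pairing $\mathfrak k$ on $M[z]$ with values in distributions, given by $\mathfrak k(Q\omega,Q'\omega)=Q\bar Q'|\omega|^2$.

For $u=\sum m_i\partial_s^i\delta\in\sM$ put $u(\lambda):=\sum m_i(-\lambda)^i$, and define
\[
J(u,u';\varphi)(\lambda):=\big\langle\mathfrak k\big(u(\lambda),u'(-\lambda)\big),\ \varphi\,\ee(\lambda\Phi)\big\rangle.
\]
Applying an operator in $\sD_{x,z}$ to $u$ or to $u'$ only changes $\varphi$. Applying $s$ or $\theta$ to $u$ amounts to applying $\partial_\lambda$ or $-\lambda\partial_\lambda$ to $J$. Applying them to $u'$ amounts to $-\partial_{\bar\lambda}$ or $-\bar\lambda\partial_{\bar\lambda}$.

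The module $V^1\sM$ is finitely generated over $\sD_{x,z}\langle s,\theta\rangle$. It is even finitely generated over $\sD_{x,z}$, because $s-\Phi$ is locally nilpotent and $\theta$ acts on each homogeneous section through $\sD_{x,z}$. So there is an integer $K\geq 0$ with $J=O(|\lambda|^K)$ for all $u,u'\in V^1\sM$ and all $\varphi$.

Choose a polynomial $b$ with roots in $[1,\infty)$ such that $b(\theta)V^1\subset V^{K+1}=s^KV^1$. Since $\lambda^K\partial_\lambda^K$ is a polynomial in $\lambda\partial_\lambda$, we see that $b(-\lambda\partial_\lambda)J$ is bounded for $|\lambda|\geq 1$ and all $u,u'\in V^1\sM$. The same holds for $b(-\bar\lambda\partial_{\bar\lambda})J$. There is a polynomial $\tilde b$ with roots in $[2,\infty)$ such that $\tilde b(x+y)\in(b(x),b(y))$. Thus $\tilde b(-|\lambda|\partial_{|\lambda|})J$ is bounded, and integration along rays shows that $J$ is bounded. By Lemma \ref{V_lemma}, we can take $u=u'=\omega\partial_s^p\delta$.
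\end{proof}

\begin{proof}[Proof of Proposition \ref{osc_proposition}]
Let $I(\lambda,z)$ be the integral for $g=\lambda\sum z_ig_i$. Lemma \ref{decay_lemma} shows that the integral of $|I(\lambda,z)|^q$ over any fixed ball of $\C^l$ is $O(|\lambda|^{-2p})$. The function $I$ is bounded, and its gradient in $z$ is $O(|\lambda|)$. So if $I_0=|I(\lambda,z_0)|$, then $|I|\geq I_0/2$ on a ball of radius $cI_0/|\lambda|$ about $z_0$. For $z_0$ in a bounded set, we get
\[
I_0^{\,q+2l}\leq C|\lambda|^{2l-2p}\leq C|\lambda|^{2l+4-2q\alpha}.
\]
It remains to take $q$ large.
\end{proof}

\section{On regularized integrals}\label{reg_section}

Fix a rational number $\gamma$ with $1<\gamma<\min\{2,\alpha\}$, and put $b:=r-d\gamma>0$.

\begin{definition}
Let $h$ be a smooth function on $\hat Y\setminus\{0\}$ with $h(zx)=|z|^{-2b}h(x)$. Choose a smooth weight $\psi$ and put $\varrho:=|f|^2e^{-d\psi}$. We define $N(h)$ as the value at $s=0$ of the meromorphic continuation of
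\[
-\int_Y\varrho^s\,|f|^{-2\gamma}h.
\]
\end{definition}

In local coordinates with $x_1=f$, the continuation is given by
\begin{equation}\label{parts_eq}
\int|x_1|^{2s-2\gamma}H=\frac{1}{(s-\gamma+1)^2}\int|x_1|^{2s-2\gamma+2}\,\partial_1\dbar_1H.
\end{equation}
There is no pole at $s=0$, so $N(h)$ does not depend on $\psi$. The same formula defines $N(|Q|^{-2\mu})$ when $0<\mu<1$ and $Q$ defines a nonsingular divisor transversal to $X$; one takes $x_2=Q$.

\begin{lemma}\label{sign_lemma}
If $\psi$ is a smooth plurisubharmonic weight, then $N(e^{-b\psi})\geq 0$.
\end{lemma}

\begin{proof}
The measure $\varrho_*(e^{-r\psi})$ on $[0,\infty)$ has a smooth density near $0$. Let $m_0>0$ be its value at $0$, and put $\nu:=\varrho_*(e^{-r\psi})-m_0\,dx$. Then $\int x^{-\gamma}d|\nu|<\infty$ and $N(e^{-b\psi})=-\int x^{-\gamma}d\nu$. For $u>0$, put
\[
\Psi(u):=u^{\alpha-1}\int_Y\big(|f|^2+ue^{d\psi}\big)^{-\alpha}=\frac{m_0}{\alpha-1}+\int\frac{u^{\alpha-1}}{(x+u)^{\alpha}}\,d\nu(x).
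\]
By \cite{bern1}, $-\log\Psi$ is convex in $\log u$. As $u\to 0$, the function $\Psi$ tends to $\Psi(0):=m_0/(\alpha-1)$. Hence $\Psi\leq\Psi(0)$. Fubini's theorem gives
\[
0\geq\int_0^\infty\big(\Psi(u)-\Psi(0)\big)u^{-\gamma}du=\frac{\Gamma(\alpha-\gamma)\Gamma(\gamma)}{\Gamma(\alpha)}\int x^{-\gamma}d\nu.\qedhere
\]
\end{proof}

Let $\sT$ be the Atiyah bundle of $L$, whose sections are the vector fields of degree $0$ on the cone. We have an exact sequence
\begin{equation}\label{atiyah_seq}
0\to\sK\to\sT\otimes L^{-d}\xrightarrow{df}\sO_Y\to 0,\qquad\sK\simeq T_Y(-\log X)\otimes L^{-d}.
\end{equation}
Let $\kappa\in H^1(Y,\sK)$ be its class. By Serre duality, $\kappa$ pairs with any smooth $\dbar$-closed $(n,n-1)$-form $\eta$ with values in $\sK^\vee$. Using $\Omega$, we also view $\eta$ as a $(0,n-1)$-form with values in $\Omega^1_Y(\log X)\otimes L^{d-r}$.

\begin{proposition}\label{hodge_proposition}
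Let $g=(g_1,\dots,g_l)$ be a basis of $R_{d-1}$, and put $h:=|g|^{-2b/(d-1)}$. For every K\"ahler form $\omega$ on $Y$ and every $\eta$ as above,
\[
|\langle\kappa,\eta\rangle|^2\leq C\,N(h)\int_Y|\eta|_\omega^2\,|f|^{2\gamma-2}h^{-1}\,\omega^n.
\]
The constant $C$ depends only on $n$, $r$, $d$, $l$ and $\gamma$.
\end{proposition}

\begin{proof}
Fix an integer $m$ with $\mu:=b/(m(d-1))<1$. We first prove the inequality with $|Q|^{-2\mu}$ in place of $h$ and $|N|$ in place of $N$, where $Q\in R_{m(d-1)}$ defines a nonsingular divisor $D$ transversal to $X$.

Contracting $f^{-\gamma}Q^{-\mu}\Omega$ with the Euler field gives a holomorphic $n$-form $\Xi$ on $Y\setminus(X\cup D)$ with values in a unitary local system $\LL$ of rank one. Let $Y'$ be the K\"ahler orbifold with underlying space $Y$ and order $q$ along $X$ and $D$, where $q\gamma,q\mu\in\Z$. Then $\LL$ extends to $Y'$, and Hodge theory holds there \cite{baily}. The form $f\Xi$ is holomorphic on $Y'$, since $\gamma<2$ and $\mu<1$.

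We need two vanishing statements. First, $H^{n,0}(Y',\LL)=0$, because the quotient of such a form by $f\Xi$ is a square integrable holomorphic section of $L^{-d}$. Second, the monodromy of $\LL$ is nontrivial around both $X$ and $D$. So $H^*(Y',\LL)$ is the cohomology of the affine variety $Y\setminus(X\cup D)$, and it vanishes above degree $n$. Hence every class of degree $n$ is primitive.

By a partition of unity, choose a smooth section $\xi$ of $\sT\otimes L^{-d}$ with $\xi f=1$ and with $\xi Q$ a smooth multiple of $Q$. Near $X$ this is possible by transversality, and elsewhere one uses a multiple of the Euler field. We also write $\xi$ for its image in $T_Y\otimes L^{-d}$. Put
\[
\nu:=\frac{1}{1-\gamma}\,\iota_{f\xi}\Xi,\qquad\sigma:=\Xi-d\nu.
\]
In coordinates with $x_1=f$, the function $\xi x_1-1$ is a smooth multiple of $x_1$. It follows that
\[
\sigma=a\,f\Xi\pm\frac{1}{1-\gamma}\,\iota_{\dbar\xi}(f\Xi)
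\]
for a smooth section $a$ of $L^{-d}$. The form $\dbar\xi$ represents $\kappa$, and it takes values in vector fields that are logarithmic along $X+D$. So $\sigma$ is a smooth closed form on $Y'$, and its class is primitive of type $(n-1,1)$.

We have $\Xi\wedge\bar\Xi=\sigma\wedge\bar\sigma+d\nu\wedge\bar\Xi+\sigma\wedge d\bar\nu$. For $\operatorname{Re}s\gg 0$, Stokes' theorem gives
\[
\int\varrho^s(\Xi\wedge\bar\Xi-\sigma\wedge\bar\sigma)=s\int\varrho^s\,\frac{d\varrho}{\varrho}\wedge(\pm\nu\wedge\bar\Xi\pm\sigma\wedge\bar\nu).
\]
The last integrand is $\varrho^s\,\Xi\wedge\bar\Xi$ times a smooth function on $Y$. By \eqref{parts_eq}, the continuation of the right side vanishes at $s=0$. Thus, by the Hodge-Riemann relations, $|N(|Q|^{-2\mu})|$ is a fixed multiple of the squared norm of the harmonic representative of $\sigma$, for every K\"ahler metric on $Y'$.

The form $\tilde\eta:=f^{\gamma-1}Q^\mu\eta$ is a smooth $\dbar$-closed $(1,n-1)$-form on $Y'$ with values in $\LL^{-1}$, and
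\[
\int\sigma\wedge\tilde\eta=\pm\frac{\langle\kappa,\eta\rangle}{\gamma-1}.
\]
The left side depends only on the Dolbeault class of the $(n-1,1)$-part of $\sigma$. Hence $|\langle\kappa,\eta\rangle|^2\leq C\,|N(|Q|^{-2\mu})|\cdot\|\tilde\eta\|^2$ for every K\"ahler metric on $Y'$.

Take the metrics $\omega_\epsilon:=\omega+\epsilon\omega'$ for $0<\epsilon\leq 1$, where $\omega'$ is K\"ahler on $Y'$. Locally $\tilde\eta$ is a sum of terms $\eta_1\wedge\eta_2$, where $\eta_1$ is a holomorphic $1$-form on $Y'$ and $\eta_2$ is a smooth $(0,n-1)$-form on $Y$. We have
\[
|\eta_1\wedge\eta_2|^2_{\omega_\epsilon}\,\omega_\epsilon^n\leq C\,|\eta_2|^2_\omega\,\sqrt{-1}\,\eta_1\wedge\bar\eta_1\wedge\omega_1^{n-1}.
\]
By dominated convergence, $\|\tilde\eta\|^2_{\omega_\epsilon}$ tends to $\int|\tilde\eta|_\omega^2\omega^n$. This proves the inequality for $|Q|^{-2\mu}$.

Now let $Q_a:=a\cdot g^{\otimes m}$, where $a$ runs over the unit sphere of $(\C^l)^{\otimes m}$ with its invariant probability measure. By Bertini's theorem, the above applies to almost every $Q_a$, and $|Q_a|^{2\mu}\leq h^{-1}$. Put
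\[
h_{a,\epsilon}:=\big(|Q_a|^2+\epsilon|g|^{2m}\big)^{-\mu}.
\]
Lemma \ref{sign_lemma} gives $N(h_{a,\epsilon})\geq 0$. The average of $h_{a,\epsilon}$ over $a$ is $c_\epsilon h$, and $c_\epsilon$ is bounded because $\mu<1$. In coordinates with $x_1=f$ and $x_2=Q_a$, the $x_1$-derivatives of $h_{a,\epsilon}$ are $O(|x_2|^{-2\mu})$ uniformly in $\epsilon$. So $N(h_{a,\epsilon})\to N(|Q_a|^{-2\mu})$ for almost every $a$, by \eqref{parts_eq}. By Fatou's lemma, the average of $|N(|Q_a|^{-2\mu})|$ is at most $CN(h)$. Averaging the inequalities for the $Q_a$ finishes the proof.
\end{proof}

For a normal valuation $W$ of $R$, put $N_\tau:=N\big(|g_\tau|^{-2b/(d-1)}\big)$, with $g_\tau$ as in \eqref{g_def}.

\begin{corollary}\label{lower_corollary}
Assume that $(\gr_WR)/(\ini f)$ is reduced, and that $\gr_WR$ has no nonzero derivation of degree $-d$. Then there is $c>0$ such that
\[
N_\tau\geq c\,|\tau|^{2A(W)-2\gamma W(f)}
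\]
for all small $\tau\neq 0$.
\end{corollary}

\begin{proof}
Let $(\sY,\sL)$ be the test configuration of $W$, with fibers $Y_\tau$. Put $f_\tau:=\tau^{-W(f)}f$ and $\Omega_\tau:=\tau^{-A(W)}\Omega$. Let $U\subset\sY$ be the open set where $\sY$ and the divisor $f_\tau=0$ are smooth over $\A^1$. Its complement has codimension at least two in $Y_0$. The sequence \eqref{atiyah_seq} for $f_\tau$ extends over $U$. We keep the notation $\sT$ and $\sK$, and write $\kappa_\tau$ for the extension class.

Sections of $\sT\otimes\sL^{-d}$ on $U\cap Y_0$ are derivations of the normal ring $\gr_WR$ of degree $-d$, so they vanish. By the lemma of Enriques-Severi-Zariski, the same holds on a general complete intersection curve $\Sigma\subset U\cap Y_0$ of suitable large degrees. Hence $H^0(\Sigma,\sK)=0$ and $\kappa_0|_\Sigma\neq 0$.

Varying the equations of $\Sigma$, we get nonsingular curves $\Sigma_{u,\tau}\subset U\cap Y_\tau$, where $u$ runs over a small ball. For each small $\tau$, the evaluation map from this family to $Y_\tau$ is a submersion. Since $H^0(\Sigma_{u,\tau},\sK)=0$, the spaces $H^1(\Sigma_{u,\tau},\sK)$ form a vector bundle. So there are sections $\zeta_{u,\tau}$ of $K_{\Sigma_{u,\tau}}\otimes\sK^\vee$, holomorphic in $(u,\tau)$, whose pairing with $\kappa_\tau$ is $1$.

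Let $\vartheta$ be a compactly supported top form on the ball with integral $1$, and let $\eta_\tau$ be the push-forward of $\zeta\wedge\vartheta$ under the evaluation map. It is a smooth $\dbar$-closed $(n,n-1)$-form with values in $\sK^\vee$, and $\langle\kappa_\tau,\eta_\tau\rangle=1$. It depends smoothly on $\tau$, including at $\tau=0$, and is supported in a fixed compact subset of $U$.

Apply Proposition \ref{hodge_proposition} to $f_\tau$, $\Omega_\tau$, $g_\tau$, $\eta_\tau$ and the K\"ahler form induced on $Y_\tau$ by a projective embedding of $\sY$. The integrand on the right is $O(|f_\tau|^{2\gamma-4})$ uniformly in $\tau$, so the integral is bounded because $\gamma>1$. The regularized integral for $f_\tau$ and $\Omega_\tau$ equals $|\tau|^{2\gamma W(f)-2A(W)}N_\tau$, and it is therefore bounded below.
\end{proof}

\begin{proposition}\label{upper_proposition}
Assume that $0<W(g_i)<t'$ for all $i$, and that $|f|\leq|\tau|^{t'}|g_\tau|^{d/(d-1)}$ for all small $\tau\neq 0$. Then $N_\tau=O\big(|\tau|^{2(\alpha-\gamma)t'-\varepsilon}\big)$ for every $\varepsilon>0$.
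\end{proposition}

\begin{proof}
Let $\chi_0\geq 0$ be a nonzero radial test function supported in the unit ball of $\C^l$, and put
\[
V(\lambda):=\int_{\hat Y}\chi_0(g_\tau)\,\ee(\lambda f)\,|\Omega|^2,\qquad\Lambda:=\tfrac14|\tau|^{-t'}.
\]
The supports of $\chi_0(g_\tau)$ lie in a fixed compact set, so we may insert a fixed cut-off $\chi$. Write $\chi_0(g_\tau)=\int\hat\chi_0(z)\,\ee(z\cdot g_\tau)\,|dz|^2$ with $\hat\chi_0$ rapidly decreasing, and let $w:=\max_iW(g_i)<t'$.

For $|\lambda|\geq\Lambda$, we have $\|z\cdot g_\tau\|\leq|\lambda|$ whenever $|z|\leq c|\lambda|^{1-w/t'}$. Proposition \ref{osc_proposition} applies to these $z$, and the contribution of the other $z$ decays faster than any power of $|\lambda|$. So $|V(\lambda)|\leq C|\lambda|^{-2\alpha+\varepsilon}$ for $|\lambda|\geq\Lambda$, with $C$ independent of $\tau$.

On the support of $\chi_0(g_\tau)$ we have $|\Lambda f|\leq 1/4$. Hence $|V(\lambda)|\leq V(0)\leq 2|V(\Lambda)|$ for all $\lambda$. Altogether,
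\begin{equation}\label{V_ineq}
|V(\lambda)|\leq C\max\{|\lambda|,\Lambda\}^{-2\alpha+\varepsilon}.
\end{equation}

For $0<s<1$, we compute $\int_{\hat Y}|f|^{-2s}\chi_0(g_\tau)|\Omega|^2$ in two ways: by integrating along the rays of the cone, and by the Fourier transform of $|f|^{-2s}$. This gives
\[
a(s)\int_Y|f|^{-2s}|g_\tau|^{-2(r-ds)/(d-1)}=\frac{\Gamma(1-s)}{\Gamma(s)}\int_\C|\lambda|^{2s-2}V(\lambda)\,|d\lambda|^2.
\]
Here $a(s)$ does not depend on $\tau$, is holomorphic for $\operatorname{Re}s<\alpha$, and is positive for real $s<\alpha$. By \eqref{V_ineq}, the integral on the right converges for $0<\operatorname{Re}s<\alpha$. Continuing to $s=\gamma$, we get $|N_\tau|\leq C\Lambda^{2\gamma-2\alpha+\varepsilon}$ for all small $\varepsilon>0$.
\end{proof}

\section{Proof of Theorem \ref{main_thm}}\label{proof_section}

Quadrics are homogeneous, and K-stable Fano manifolds are K\"ahler-Einstein \cite{CDS,tian}. So we assume that $(Y,L,d)\neq(\pr^n,\sO(1),2)$ and that $X$ is not K-stable, and derive a contradiction. Take $v$ and $W$ as in Lemma \ref{optimal_lemma} and Proposition \ref{ext_proposition}, and put $t:=W(f)$.

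Let $\gamma$ be as in \S\ref{reg_section}, and let $t'<t-\frac{d}{d-1}\beta(W)$. We claim that
\begin{equation}\label{key_ineq}
A(W)\geq\gamma t+(\alpha-\gamma)t'.
\end{equation}
Adding $\sigma\deg$ to $W$ increases $A(W)$ by $r\sigma$, increases $t$ by $d\sigma$, and increases each $W(g_i)$ by $(d-1)\sigma$. If we also increase $t'$ by $d\sigma$, then the claim is unchanged. So, in proving it, we may assume that $0<W(g_i)<t'$. By Corollary \ref{hull_corollary}, Proposition \ref{upper_proposition} applies. Comparing it with Corollary \ref{lower_corollary} as $\tau\to 0$ gives \eqref{key_ineq}.

Let $t'$ tend to $t-\frac{d}{d-1}\beta(W)$, and substitute $A(W)=\beta(W)+rS(W)$. We get
\[
\Big(1+\frac{(\alpha-\gamma)d}{d-1}\Big)\beta(W)\geq\alpha\big(t-dS(W)\big).
\]
Letting $\gamma$ tend to $\min\{2,\alpha\}$, we obtain $\beta(W)\geq c_1(t-dS(W))$, where
\[
c_1:=\begin{cases}
r/d&\text{if }r\leq 2d,\\[4pt]
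\dfrac{r(d-1)}{d(r-d-1)}&\text{if }r>2d.
\end{cases}
\]
In the first case $c_1>1>c_0$. In the second case $c_1>c_0$ is equivalent to \eqref{main_ineq}, since
\[
rn(d-1)-\big(d(n+1)-r\big)(r-d-1)=d(d-1)(n+1)-(r-2d)(n+1-r).
\]

On the other hand, \eqref{Y_ineq}, Proposition \ref{ext_proposition} \eqref{ext2} and $\beta(v)\leq 0$ give
\[
0\leq\beta(W)\leq c_0\big(t-dS(W)\big).
\]
As $c_1>c_0>0$, we conclude that $t=dS(W)$ and $\beta(W)=0$. After passing to a multiple, $W-S(W)\deg$ is therefore given by a one-parameter subgroup of $G$, for which the lowest weight of $f$ is $0$. This subgroup is trivial by Lemma \ref{git_lemma}. Hence $W$ is proportional to $\deg$, and so is $v$. This contradicts the choice of $v$, and Theorem \ref{main_thm} is proved.

\begin{thebibliography}{KLPZ26}

\bibitem[AD11]{AD}
C.\ Arezzo and A.\ Della Vedova, \emph{On the K-stability of complete intersections in polarized manifolds}, Adv.\ Math.\ \textbf{226} (2011).

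\bibitem[AGP06]{AGP}
C.\ Arezzo, A.\ Ghigi and G.\ P.\ Pirola, \emph{Symmetries, quotients and K\"ahler-Einstein metrics}, J.\ Reine Angew.\ Math.\ \textbf{591} (2006).

\bibitem[AZ22]{AZ1}
H.\ Abban and Z.\ Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math.\ Pi \textbf{10} (2022).

\bibitem[AZ23]{AZ2}
H.\ Abban and Z.\ Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math.\ J.\ \textbf{172} (2023).

\bibitem[Bai56]{baily}
W.\ L.\ Baily, \emph{The decomposition theorem for V-manifolds}, Amer.\ J.\ Math.\ \textbf{78} (1956).

\bibitem[BHJ17]{BHJ1}
S.\ Boucksom, T.\ Hisamoto and M.\ Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann.\ Inst.\ Fourier \textbf{67} (2017).

\bibitem[BHJ19]{BHJ2}
S.\ Boucksom, T.\ Hisamoto and M.\ Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J.\ Eur.\ Math.\ Soc.\ \textbf{21} (2019).

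\bibitem[BL16]{BL}
B.\ Berndtsson and L.\ Lempert, \emph{A proof of the Ohsawa-Takegoshi theorem with sharp estimates}, J.\ Math.\ Soc.\ Japan \textbf{68} (2016).

\bibitem[BM21]{BM}
V.\ Benedetti and L.\ Manivel, \emph{On the automorphisms of hyperplane sections of generalized Grassmannians}, arXiv:2110.00255.

\bibitem[BP08]{BP}
B.\ Berndtsson and M.\ P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math.\ J.\ \textbf{145} (2008).

\bibitem[Brm16]{berman}
R.\ Berman, \emph{K-polystability of $\Q$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent.\ Math.\ \textbf{203} (2016).

\bibitem[Brn09]{bern1}
B.\ Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann.\ of Math.\ \textbf{169} (2009).

\bibitem[Brn15]{bern2}
B.\ Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent.\ Math.\ \textbf{200} (2015).

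\bibitem[BX19]{BX}
H.\ Blum and C.\ Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann.\ of Math.\ \textbf{190} (2019).

\bibitem[CDD26]{CDD}
L.\ Campo, K.\ DeVleming and T.\ Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

\bibitem[CDS15]{CDS}
X.\ Chen, S.\ Donaldson and S.\ Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds, I--III}, J.\ Amer.\ Math.\ Soc.\ \textbf{28} (2015).

\bibitem[Che00]{chen}
X.\ Chen, \emph{The space of K\"ahler metrics}, J.\ Differential Geom.\ \textbf{56} (2000).

\bibitem[CS18]{CS}
I.\ Cheltsov and C.\ Shramov, \emph{K\"ahler-Einstein Fano threefolds of degree $22$}, arXiv:1803.02774.

\bibitem[Fjt17]{unstable}
K.\ Fujita, \emph{Examples of K-unstable Fano manifolds with the Picard number $1$}, Proc.\ Edinb.\ Math.\ Soc.\ \textbf{60} (2017).

\bibitem[Fjt19a]{vst}
K.\ Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J.\ Reine Angew.\ Math.\ \textbf{751} (2019).

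\bibitem[Fjt19b]{alpha}
K.\ Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J.\ Inst.\ Math.\ Jussieu \textbf{18} (2019).

\bibitem[Fjt21]{V22}
K.\ Fujita, \emph{On Fano threefolds of degree $22$ after Cheltsov and Shramov}, arXiv:2107.04816.

\bibitem[HS26]{HS}
T.\ H.\ H\`a and A.\ Sivakumar, \emph{Polynomial interpolation and the Waldschmidt constant of points in projective space}, arXiv:2608.16040.

\bibitem[KLPZ26]{KLPZ}
A.-S.\ Kaloghiros, Y.\ Liu, A.\ Petracci and J.\ Zhao, \emph{The boundary of K-moduli of prime Fano threefolds of genus twelve}, arXiv:2603.29827.

\bibitem[KM98]{KoMo}
J.\ Koll\'ar and S.\ Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math., \textbf{134}, Cambridge University Press, 1998.

\bibitem[KS21]{KS}
S.\ Kebekus and C.\ Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J.\ Amer.\ Math.\ Soc.\ \textbf{34} (2021).

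\bibitem[LS14]{LS}
C.\ Li and S.\ Sun, \emph{Conical K\"ahler-Einstein metrics revisited}, Comm.\ Math.\ Phys.\ \textbf{331} (2014).

\bibitem[LWX21]{LWX}
C.\ Li, X.\ Wang and C.\ Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J.\ Amer.\ Math.\ Soc.\ \textbf{34} (2021).

\bibitem[LX26]{LX}
K.\ Liu and H.\ Xu, \emph{K\"ahler-Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[LXZ22]{LXZ}
Y.\ Liu, C.\ Xu and Z.\ Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann.\ of Math.\ \textbf{196} (2022).

\bibitem[MP16]{MP}
M.\ Musta\c{t}\u{a} and M.\ Popa, \emph{Restriction, subadditivity, and semicontinuity theorems for Hodge ideals}, arXiv:1606.05659.

\bibitem[Par25]{park}
S.\ G.\ Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, arXiv:2510.14352.

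\bibitem[Ram87]{ramanathan}
A.\ Ramanathan, \emph{Equations defining Schubert varieties and Frobenius splitting of diagonals}, Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ \textbf{65} (1987).

\bibitem[Sai88]{saito1}
M.\ Saito, \emph{Modules de Hodge polarisables}, Publ.\ Res.\ Inst.\ Math.\ Sci.\ \textbf{24} (1988).

\bibitem[Sai90]{saito2}
M.\ Saito, \emph{Mixed Hodge modules}, Publ.\ Res.\ Inst.\ Math.\ Sci.\ \textbf{26} (1990).

\bibitem[Ste85]{steenbrink}
J.\ Steenbrink, \emph{Semicontinuity of the singularity spectrum}, Invent.\ Math.\ \textbf{79} (1985).

\bibitem[Tia15]{tian}
G.\ Tian, \emph{K-stability and K\"ahler-Einstein metrics}, Comm.\ Pure Appl.\ Math.\ \textbf{68} (2015).

\bibitem[TY91]{TY}
G.\ Tian and S.-T.\ Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature, II}, Invent.\ Math.\ \textbf{106} (1991).

\bibitem[Wah83]{wahl}
J.\ Wahl, \emph{A cohomological characterization of $\pr^n$}, Invent.\ Math.\ \textbf{72} (1983).

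\bibitem[XZ26]{XZ}
C.\ Xu and Z.\ Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\end{thebibliography}
\end{document}
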